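\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spn}{span}

\title{Simplices of every dimension in thin subsets of vector spaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

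\begin{document}
\maketitle

\begin{abstract}
Let $d\ge3$ and $\theta=\max\{\frac14-\varepsilon,\frac12-\frac{30}d\}$. We show that any $Cq^{d-\theta}$ points of $\F_q^d$ include an isometric copy of each $k$-simplex, for all $k\le d$. No $\theta>\frac12$ has this property, and in the plane no $\theta>0$ does. The proofs rest on estimates for averages over groups of rigid motions.
\end{abstract}

\tableofcontents

\section{Introduction}

A recurring theme of geometric Ramsey theory is that a large set cannot avoid a given configuration. Furstenberg, Katznelson and Weiss (\cite{FKW}) showed that a planar set of positive upper density realizes all large distances. Bourgain (\cite{Bo}) found, in such a subset of $\mathbb R^d$, all large dilates of any $k$-simplex with $k<d$. Over a finite field $\F_q$ of odd order, Hart and Iosevich (\cite{HI}) discovered that a density as small as a negative power of $q$ can suffice.

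\begin{definition}
A $k$-simplex is a set of $k+1$ affinely independent points of $\F_q^d$.
\end{definition}

\begin{definition}
Write $\|x\|=x\cdot x=x_1^2+\dots+x_d^2$. A rigid motion is a map $x\mapsto Ox+z$ with $O^tO=I$. An isometric copy of a set is its image under a rigid motion.
\end{definition}

Hart and Iosevich proved that $E\subset\F_q^d$ contains the $k$-simplices with non-zero side lengths if $d>\binom{k+1}2$ and $|E|\ge Cq^{\frac{kd}{k+1}+\frac k2}$. Vinh (\cite{Vi}) lowered the exponent to $\frac{d-1}2+k$ for $d\ge2k$; see also \cite{IP}. Parshall (\cite{Pa}) obtained the exponent $d-\frac{d+r-2k}{k+1}$ for a simplex whose Gram matrix has rank $r$, provided that $d>2k-r$. This saves only $q^{1/d}$ when $k=r=d-1$, and it excludes $k=d$ and some degenerate simplices for each $k\ge d/2$. The published results we know for $k=d$ (\cite{CHISU}, \cite{BHIPR}) produce a positive proportion of the simplices rather than a prescribed one. The same holds for the recent theorem of Pham, Shen and Xue (\cite{PSX}) for $k<d$.

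Our main result covers the whole range of $k$, with no condition on the simplex.

\begin{theorem}\label{main}
Let $d\ge3$, $0<\varepsilon<\frac14$ and
$$\theta=\max\Big\{\frac14-\varepsilon,\ \frac12-\frac{30}d\Big\}.$$
There is $C=C(d,\varepsilon)$ such that, for every odd $q$, every $E\subset\F_q^d$ with $|E|\ge Cq^{d-\theta}$ contains an isometric copy of every $k$-simplex, for all $k\le d$.
\end{theorem}

Simple examples show that neither the constant $\frac12$ nor the hypothesis $d\ge3$ can be improved.

\begin{theorem}\label{sharp}
{\rm(i)} For every $d\ge2$ and odd $q$, some $E\subset\F_q^d$ with $|E|\ge(2d)^{-1/2}q^{d-\frac12}$ contains no isometric copy of $\{0,e_1,\dots,e_d\}$.

{\rm(ii)} For every prime $p\equiv1\pmod4$, there are a triangle and a set $E\subset\F_p^2$ with $|E|\ge p^2e^{-c\sqrt{\log p}}$ containing no isometric copy of it. Here $c$ is an absolute constant.
\end{theorem}

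Thus the critical exponent for containing all simplices is $d-\frac12+O(1/d)$, and it is less than $d$ for each $d\ge3$. We have not decided whether it equals $d-\frac12$ for a fixed $d$, nor whether there is a power saving in the plane when $q\equiv3\pmod 4$. For $k$ small compared with $d$, the earlier bounds remain stronger.

The method is to split a $d$-simplex into two opposite faces and write the number of copies as an inner product of two functions on the group of rigid motions. Each function is invariant under the stabilizer of one face, so the error is governed by the angle between two spaces of invariants. This resembles the swap walks of \cite{AJT} and \cite{DD}. In high dimensions we use faces of equal size. We estimate the angle through Heisenberg subgroups, a device familiar from \cite{EJ} and \cite{KO}, and we show that the norms of the two functions are just small enough to match it. For general $d$ we place all but four vertices one at a time, in the spirit of \cite{HI} and \cite{Pa}, and split the last four into two edges.

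\section{Preliminaries and Definitions}

Equip $\V=\F_q^d\oplus\F_q^2$ with the non-degenerate form
$$(x,s,t)\cdot(x',s',t')=x\cdot x'+st'+ts',$$
and again write $\|u\|=u\cdot u$. Call $u$ isotropic if $\|u\|=0$. Put $\one=(0,0,1)$, and $\hat x=(x,1,-\|x\|/2)$ for $x\in\F_q^d$. The $\hat x$ are exactly the isotropic vectors with $\hat x\cdot\one=1$, and $\hat x\cdot\hat y=-\|x-y\|/2$. This identifies the group $G$ of rigid motions with the stabilizer of $\one$ in $O(\V)$, and $\one^\perp$ with the space of affine functions $x\mapsto u\cdot\hat x$.

For subspaces $U,U'\subset\V$, let $\rk(U,U')$ be the rank of the form on $U\times U'$, and let $\rk U=\rk(U,U)$. Passing to a hyperplane of $U$ lowers these by at most $1$ and $2$ respectively. If $\rk U\ge3$, then $U$ contains a hyperbolic plane and hence is spanned by isotropic vectors.

For $U\subset\one^\perp$ define
$$G_U=\{g\in O(\V):\ g\text{ fixes }U^\perp\text{ pointwise}\}=\{g\in O(\V):\ (g-1)\V\subset U\}.$$
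Then $G_U\subset G_{\one^\perp}=G$, and $G_U$ commutes with $G_{U'}$ if $U\perp U'$.

\begin{lemma}[Orbits]\label{orbit}
If $x\in\V\setminus U^\perp$, then
$$G_Ux=\{x'\in x+U:\ \|x'\|=\|x\|,\ x'\notin U^\perp\},\qquad |G_Ux|\approx q^{\dim U-1}.$$
\end{lemma}

\begin{proof}
The first assertion is Witt's extension theorem. If $x\not\perp U\cap U^\perp$, the equation $\|u\|+2u\cdot x=0$ has exactly $q^{\dim U-1}$ solutions $u\in U$, and $x+u\notin U^\perp$ for all of them. Otherwise $x\in U+U^\perp$, and the orbit is a translate of the preimage in $U$ of a non-empty sphere, origin removed, in the non-degenerate space $U/(U\cap U^\perp)$. Such a sphere has $\approx q^{\rk U-1}$ points.
\end{proof}

\subsection{Notation}
We write $X\lesssim Y$ or $X=O(Y)$ for $|X|\le CY$, and $X\approx Y$ for $X\lesssim Y\lesssim X$. Constants depend only on $d$, $\varepsilon$ and any subscripts. The symbols $o(1)$ and $\sim$ refer to $q\to\infty$, and $q$ is assumed large except in the last section.

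The symbols $\E$, $\PP$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ refer to the uniform probability measure on $G$. The group acts on $L^2(G)$ by $(h\phi)(g)=\phi(gh)$. For a subgroup $\Gamma$, the average $P_\Gamma=|\Gamma|^{-1}\sum_{h\in\Gamma}h$ is the orthogonal projection onto the $\Gamma$-invariant functions. It preserves positivity and commutes with multiplication by $\Gamma$-invariant functions. We abbreviate $P_{G_U}$ to $P_U$. Finally, $E(x)$ is the indicator function of $E$, and $\alpha=|E|q^{-d}$.

\section{Proof of the main result}

Fix a $d$-simplex $v_0,\dots,v_d$, and for $S\subset\{0,\dots,d\}$ set
$$f_i(g)=\alpha^{-1}E(gv_i),\qquad \mu_S=\prod_{i\in S}f_i,\qquad \Lambda=\E f_0f_1\cdots f_d.$$
Since $|G|\sim2q^{\binom{d+1}2}$, the number of labelled copies of the simplex in $E$ is
$$|G|\alpha^{d+1}\Lambda=(2+o(1))|E|^{d+1}q^{-\binom{d+1}2}\Lambda.$$

\begin{theorem}\label{count}
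The following hold uniformly in $E$ and the simplex.

{\rm(a)} If $d>60$ and $\alpha\ge q^{-\frac12+\frac{30}d}$, then $\Lambda=1+o(1)$.

{\rm(b)} If $d\ge3$ and $\alpha\ge q^{-\frac14+\varepsilon}$, then $\Lambda\ge1-o(1)$.
\end{theorem}

Theorem \ref{main} follows, because every simplex extends to a $d$-simplex and a large $C$ rules out small $q$.

Let $n_0,\dots,n_d$ be the basis of $\one^\perp$ given by the barycentric coordinates, so that $n_i\cdot\hat v_j=\delta_{ij}$ and $\sum n_i=\one$. Put $U_S=\spn\{n_i:i\in S\}$. The group $G_{U_{S^c}}$ fixes $v_i$ for $i\in S$, so it leaves $\mu_S$ invariant. Both parts of Theorem \ref{count} use the following consequence of the Fourier decay of spheres, proved in Section \ref{secsphere}.

\begin{lemma}\label{sphere}
If $d\ge3$, then for every subgroup $\Gamma\subset G$,
$$\|P_\Gamma f_i-1\|_2^2\lesssim\alpha^{-1}\big(|\Gamma v_i|^{-1}+q^{-\lfloor(d-1)/2\rfloor}\big).$$
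\end{lemma}

\subsection{Proof of Theorem \ref{count}(a): two faces of equal size}

Write $\alpha=Kq^{-1/2}$, so that $K\ge q^{30/d}$. We need the following angle estimate, proved in Section \ref{secangle}.

\begin{lemma}\label{angle}
Let $U,U'\subset\one^\perp$, $\rho=\rk(U,U')$ and $\lambda(U,U')=\|P_UP_{U'}-P_{U+U'}\|_\op$.

{\rm(i)} If $\rk U\ge\max\{\rho,5\}$ and $\rk U'\ge3$, then $\lambda(U,U')\lesssim q^{2-\rho/2}$.

{\rm(ii)} If $\rk U\ge\rho+4$, and both $U\cap U'^\perp$ and $U'\cap U^\perp$ have rank at least $9$, then $\lambda(U,U')\lesssim q^{-\rho/2}$.
\end{lemma}

A symmetric matrix of rank at least $k$ has a non-singular principal submatrix of order $k$ or $k+1$, because a non-zero Schur complement has one of order $1$ or $2$. The matrix $(n_i\cdot n_j)$ has rank $d$. Set aside a non-singular principal block of order $9$ or $10$. What remains has rank at least $d-20$, so it contains a non-singular principal block of order $\lfloor d/2\rfloor$ or $\lfloor d/2\rfloor+1$. Let $A$ index the latter, and let $B=A^c$. Then
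$$\tfrac{d-1}2\le|A|,|B|\le\tfrac{d+3}2,\qquad \rk U_A=|A|,\qquad\rk U_B\ge9.$$

In this subsection $S$ is always a non-empty subset of $A$ or of $B$. If $i\in S$, $U_{S^c}\subset Z\subset\one^\perp$ and $Z\not\perp\hat v_i$, then $\dim Z\ge\frac{d+1}2$. So Lemmas \ref{orbit} and \ref{sphere} give
\begin{equation}\label{tiny}
\alpha^{1-|S|}\|P_Zf_i-1\|_2\lesssim\alpha^{-\frac{d+2}2}q^{-\frac{d-2}4}=qK^{-\frac{d+2}2}\le q^{-1}.
\end{equation}

We shall use the following \emph{flag} of a subspace $Z\subset\one^\perp$. The map $u\mapsto(u\cdot\hat v_i)_{i\in S}$ on $Z$ has kernel $Z\cap U_{S^c}$. Let $m$ be its rank, and label the elements of $S$ as $1,\dots,|S|$ so that the first $m$ coordinates are independent on $Z$. Put
$$Z_k=\{u\in Z:\ u\cdot\hat v_l=0\text{ for }k<l\le m\},\qquad1\le k\le m.$$
Then $Z_1\subset\dots\subset Z_m=Z$, the group $G_{Z_k}$ fixes $v_{k+1},\dots,v_m$, and $Z_k\not\perp\hat v_k$.

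\begin{lemma}\label{crude}
We have $\E\mu_S=1+O(q^{-1})$. If $Z\supset U_{S^c}$ has codimension $r$ in $\one^\perp$, then $P_Z\mu_S\le\alpha^{-r}+R$ pointwise, where $\|R\|_2\lesssim q^{-1}$.
\end{lemma}

\begin{proof}
The flag of $Z$ has length $m=|S|-r$, and $\mu_S\le\alpha^{-r}f_1\cdots f_m$. Telescoping,
$$P_Z(f_1\cdots f_m)-1=\sum_{k=1}^mP_Z\big((P_{Z_k}f_k-1)f_{k+1}\cdots f_m\big).$$
By \eqref{tiny} this has norm $O(\alpha^rq^{-1})$. The case $Z=\one^\perp$ gives the first assertion.
\end{proof}

Call $(S,W)$ \emph{admissible} if $W\subset\one^\perp$ is a subspace with
$$\one\notin W,\qquad W\perp U_{S^c},\qquad W\cap U_{S^c}=0.$$
Its \emph{defect} $r=|S|-\dim W$ is the codimension of $W\oplus U_{S^c}$ in $\one^\perp$, and its \emph{energy} is $\cE(S,W)=\|P_W\mu_S\|_2^2$. We claim that
\begin{equation}\label{defect}
r\ge1,\qquad\rk W\ge\dim W-r.
\end{equation}
If $r=0$, write $\one=w+u$ with $w\in W$ and $u\in U_{S^c}$. Then $w$ is orthogonal to both summands, so it is a multiple of $\one$, hence zero. But $\one\notin U_{S^c}$, a contradiction. For the second inequality, $(W\cap W^\perp)\oplus\F_q\one$ lies in $(W+U_{S^c})^\perp$, which has dimension $r+1$.

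\begin{lemma}\label{young}
For admissible $(S,W)$ we have $\cE(S,W)\lesssim q^2\alpha^{-r}$.
\end{lemma}

\begin{proof}
The flag of $W$ has length $m=|S|-r\le\frac{d+1}2$, and $\dim W_k=k$. Let $\cB_k\subset G$ be the set where $P_{W_k}f_k>2$. Lemmas \ref{orbit} and \ref{sphere} give $\PP(\cB_k)\lesssim\alpha^{-1}q^{1-k}$.

The space $Z=\spn(\one,\hat v_k,W_k)^\perp$ contains $U_{S^c}$ and has codimension at most $k+1$ in $\one^\perp$. The group $G_Z$ fixes the orbit $G_{W_k}v_k$ pointwise, so $\cB_k$ is $G_Z$-invariant. By Lemma \ref{crude} and $\alpha\ge q^{-1/2}$,
\begin{equation}\label{badmass}
\E\mu_S1_{\cB_k}\lesssim\alpha^{-k-1}\PP(\cB_k)+\PP(\cB_k)^{1/2}\lesssim q^2\alpha^k.
\end{equation}

Partition $G$ into $\cD_0,\dots,\cD_m$, where $g\in\cD_k$ if $k$ is the largest index with $g\in\cB_k$, and $g\in\cD_0$ if there is no such index. Then
$$\mu_S1_{\cD_k}\le\alpha^{-r-k}\prod_{k<l\le m}f_l1_{G\setminus\cB_l}.$$
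The factor with index $l$ is $G_{W_j}$-invariant for $j<l$, and its image under $P_{W_l}$ is at most $2$. Applying $P_{W_{k+1}},\dots,P_{W_m}$ in turn gives $P_W(\mu_S1_{\cD_k})\lesssim\alpha^{-r-k}$ pointwise. The mean of this function is $O(q^2\alpha^k)$, by \eqref{badmass} or, for $k=0$, by Lemma \ref{crude}. Its squared norm is therefore $O(q^2\alpha^{-r})$. Sum over $k$.
\end{proof}

When $W$ is large, an induction removes the factor $q^2$.

\begin{lemma}\label{energy}
For admissible $(S,W)$ we have
$$\cE(S,W)\lesssim\alpha^{-r}\big(1+q^2K^{-2(\dim W-r-10)}\big).$$
\end{lemma}

\begin{proof}
We induct on $|S|$. If $\rk W\le10$, the bound follows from \eqref{defect} and Lemma \ref{young}. Suppose that $\rk W\ge11$. Since $r\ge1$, there is $j\in S$ with $n_j\notin W+U_{S^c}$. Put
$$S'=S\setminus\{j\},\qquad W'=W\cap n_j^\perp,\qquad U=U_{S^c\cup\{j\}}.$$
Then $(S',W')$ is admissible. Since $W'\perp U$, both $\mu_{S'}$ and $P_{W'}\mu_{S'}$ are $G_U$-invariant. Write $\cE,\cE'$ for the two energies, and note that $\mu_S\le\alpha^{-1}\mu_{S'}$.

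If $W'=W$, the new defect is $r-1$. By \eqref{tiny},
$$\cE\le\alpha^{-1}\langle\mu_S,P_W\mu_{S'}\rangle=\alpha^{-1}\langle P_Uf_j,\ \mu_{S'}P_W\mu_{S'}\rangle\lesssim\alpha^{-1}(\cE'+\sqrt{\cE'}).$$
As $\cE'\ge(\E\mu_{S'})^2\gtrsim1$, we get $\cE\lesssim\alpha^{-1}\cE'$, which suffices.

If $W'\ne W$, the new defect is $r$ and $\dim W'=\dim W-1$. We have $\rk(U,W)=1$, and the spaces $U\cap W^\perp=U_{S^c}$ and $W\cap U^\perp=W'$ have rank at least $9$. Also $U+W$ has codimension $r-1$. Lemma \ref{angle}(ii) and then Lemma \ref{crude} give
\begin{align*}
\cE&\le\alpha^{-1}\langle P_W\mu_S,P_{W'}\mu_{S'}\rangle\\
&=\alpha^{-1}\langle P_W\mu_S,P_{U+W}\mu_{S'}\rangle+O\big(K^{-1}\sqrt{\cE\cE'}\big)\\
&\lesssim\alpha^{-r}+\sqrt{\cE}+K^{-1}\sqrt{\cE\cE'}.
\end{align*}
Hence $\cE\lesssim\alpha^{-r}+K^{-2}\cE'$, which closes the induction.
\end{proof}

Now let $\rho=\rk(U_A,U_B)$, $W_A=U_A\cap U_B^\perp$ and $W_B=U_B\cap U_A^\perp$. The pairs $(A,W_A)$ and $(B,W_B)$ are admissible with defect $\rho$, so $\rho\ge1$. The functions $\mu_A$ and $P_{W_A}\mu_A$ are $G_{U_B}$-invariant, and likewise with $A$ and $B$ exchanged. Therefore
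$$\Lambda=\langle\mu_A,\mu_B\rangle=\langle P_{W_A}\mu_A,P_{W_B}\mu_B\rangle,$$
and
\begin{equation}\label{final}
|\Lambda-\E\mu_A\,\E\mu_B|\le\lambda(U_A,U_B)\sqrt{\cE(A,W_A)\,\cE(B,W_B)}.
\end{equation}

If $\rho>d/7$, Lemmas \ref{angle}(i) and \ref{young} bound \eqref{final} by a constant times
$$q^{4-\rho/2}\alpha^{-\rho}=q^4K^{-\rho}\le q^{-2/7}.$$
If $\rho\le d/7$, then, since $d>60$, both $W=W_A$ and $W=W_B$ satisfy
$$\dim W-\rho-10\ge\frac{d-1}2-\frac{2d}7-10\ge\frac d{30}.$$
By Lemma \ref{energy} both energies are $O(\alpha^{-\rho})$, and by \eqref{defect} Lemma \ref{angle}(ii) applies. So \eqref{final} is $O(K^{-\rho})=o(1)$. In both cases Lemma \ref{crude} gives $\Lambda=1+o(1)$. This proves part (a).

\subsection{Proof of Theorem \ref{count}(b): two opposite edges}

For $a,b\in\V$ let $a\wedge b$ be the skew-adjoint operator $x\mapsto(x\cdot b)a-(x\cdot a)b$. For $i\neq j$, the operator $X=X_{ij}=n_i\wedge n_j$ satisfies $X^3=\kappa X$, where $\kappa=(n_i\cdot n_j)^2-\|n_i\|\|n_j\|$. The identity
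$$(1+tX+cX^2)(1-tX+cX^2)=1+(2c+\kappa c^2-t^2)X^2$$
shows that
$$T_{ij}=\{1+tX+cX^2:\ t^2=2c+\kappa c^2\}$$
is a subgroup of $G$, parametrized by a smooth conic with $q+O(1)$ points. It fixes every vertex other than $v_i$ and $v_j$. An element fixing $v_j$ has $c\|n_i\|=0$ and $t=-c\,n_i\cdot n_j$, which forces $t=c=0$. The same goes for $v_i$, so both orbits have $q+O(1)$ points.

For a graph $\cG$ on $\{0,\dots,d\}$, let $\Gamma_\cG$ be generated by the $T_{ij}$ with $\{i,j\}\in\cG$, and write $P_\cG=P_{\Gamma_\cG}$. Let $\cK_S$ be the complete graph on $S$. The next two lemmas are proved in Sections \ref{secgap} and \ref{secmove}.

\begin{lemma}\label{gap}
For all graphs $\cG,\cH$ we have $\|P_\cG P_\cH-P_{\cG\cup\cH}\|_\op\le\lambda$, where $\lambda=O(q^{-\frac12+\varepsilon})$.
\end{lemma}

\begin{lemma}\label{move}
Let $d\ge3$, $\|v_0-v_1\|\ne0$ and $\cG\supset\cK_{\{0,1\}}\cup\cK_{\{2,\dots,d\}}$. If $\Gamma_0$ is the stabilizer of $v_0$ in $\Gamma_\cG$, then $|\Gamma_0v_1|\gtrsim q$.
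\end{lemma}

Note that $\lambda\alpha^{-2}=o(1)$. If $w\ge0$ is $\Gamma_{\cG\cup\cH}$-invariant and $\phi$ is $\Gamma_\cH$-invariant, Lemma \ref{gap} applied to $\sqrt w\,\phi$ gives
\begin{equation}\label{weighted}
\E w|P_\cG\phi-P_{\cG\cup\cH}\phi|^2\le\lambda^2\,\E w|\phi|^2.
\end{equation}
In the setting of Lemma \ref{move}, Cauchy--Schwarz gives
$$|P_\cG(f_0f_1)-P_\cG f_0|^2=\big|P_\cG\big(f_0(P_{\Gamma_0}f_1-1)\big)\big|^2\le\alpha^{-1}P_\cG f_0\cdot P_\cG|P_{\Gamma_0}f_1-1|^2.$$
By Lemma \ref{sphere}, both $P_\cG f_0-1$ and $P_{\Gamma_0}f_1-1$ have squared norm $O(\alpha^{-1}q^{-1})$. Markov's inequality then yields, for $0<\delta<1$,
\begin{equation}\label{pair}
\PP\big(|P_\cG(f_0f_1)-1|>\delta\big)\lesssim\delta^{-2}\alpha^{-2}q^{-1}.
\end{equation}

The $\hat v_i$ form a basis of a hyperplane in $\V$, so the matrix $(\|v_i-v_j\|)$ has rank at least $d$. Hence some edge has non-zero length. If $d\ge4$ there are two disjoint such edges, since otherwise these edges form a star or a triangle and the rank is at most $3$. Put $A=\{0,1\}$ and $B=\{2,3\}$. Number the vertices so that $A$, and also $B$ if $d\ge4$, has non-zero length. Write $P=P_{\cK_A\cup\cK_B}$.

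\medskip
\emph{The case $d=3$.} Lemma \ref{sphere} gives $\E\mu_A=\langle f_0,P_{T_{12}}f_1\rangle=1+o(1)$, so $\|\mu_A\|_2\lesssim\alpha^{-1}$. The same holds for $B$. By Lemma \ref{gap}, \eqref{pair} and $\mu_B\le\alpha^{-2}$,
$$\Lambda=\langle P\mu_A,\mu_B\rangle+O(\lambda\alpha^{-2})\ge(1-\delta)\big(\E\mu_B-O(\delta^{-2}\alpha^{-4}q^{-1})\big)-o(1).$$
The right side tends to $1-\delta$, and $\delta$ is arbitrary.

\medskip
\emph{The case $d\ge4$.} Let $[k]=\{0,\dots,k\}$. Define weights by
$$\omega_d=1,\qquad\omega_{k-1}=\frac{\omega_kf_k}{\max\{1,P_{\cK_{[k]}}f_k\}}.$$
Inductively, $\omega_k$ is $\Gamma_{\cK_{[k]}}$-invariant, $\omega_k\le f_{k+1}\cdots f_d$, and $\E\omega_{k-1}\le\E\omega_k\le1$.

We argue along an arbitrary sequence of sets and simplices with $q\to\infty$. Say that $\phi\to1$ in $\omega$-measure if $\E\,\omega1_{\{|\phi-1|>\delta\}}\to0$ for every $\delta>0$. Call $(J,\cG)$ a \emph{$k$-pair} if $\cG\subset\cK_{[k]}$ and either $J$ consists of one non-isolated vertex of $\cG$, or $J\in\{A,B\}$ is an edge of $\cG$.

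\medskip
\noindent\textbf{Claim.} For $3\le k\le d$ we have $\E\omega_k\to1$, and $P_\cG\mu_J\to1$ in $\omega_k$-measure for every $k$-pair $(J,\cG)$.
\medskip

First let $k=d$. For $|J|=1$ use Lemma \ref{sphere}. For $|J|=2$, Lemma \ref{gap} lets us replace $\cG$ by $\cG\cup\cK_{J^c}$ with an $L^2$ error of at most $\lambda\alpha^{-2}$, and then \eqref{pair} applies.

Assume the claim for some $k\ge4$, let $(J,\cG)$ be a $(k-1)$-pair, and put $\cG'=\cG\cup\cK_{[k]\setminus J}$. Then $(J,\cG')$, $(\{k\},\cG')$ and $(\{k\},\cK_{[k]})$ are $k$-pairs. Hence
$$P_{\cG'}\omega_{k-1}=\omega_kh,\qquad\text{where }h=\frac{P_{\cG'}f_k}{\max\{1,P_{\cK_{[k]}}f_k\}}\to1\text{ in $\omega_k$-measure}.$$
Since $h\ge0$ and $\E\omega_kh\le\E\omega_k$, we get $\E\omega_k|h-1|\le2\E\omega_k(1-h)_+\to0$. Thus $\omega_{k-1}$ and $\omega_k$ give each $\Gamma_{\cG'}$-invariant set the same mass, up to a uniform $o(1)$. In particular $\E\omega_{k-1}\to1$, and $P_{\cG'}\mu_J\to1$ in $\omega_{k-1}$-measure. On the set $\Omega=\{P_{\cG'}\mu_J\le2\}$, the bound $\omega_{k-1}\le\alpha^{-1}\omega_k$ and \eqref{weighted} give
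$$\E\,\omega_{k-1}1_\Omega|P_\cG\mu_J-P_{\cG'}\mu_J|^2\le\alpha^{-1}\lambda^2\,\E\,\omega_k1_\Omega\,\mu_J^2\le2\lambda^2\alpha^{-3}\to0.$$
This proves the claim for $k-1$.

Finally, let $w$ equal $\omega_3$ where both $P\mu_A\le2$ and $P\mu_B\le2$, and $0$ elsewhere. Then $\E w\mu_A^2$ and $\E w\mu_B^2$ are at most $2\alpha^{-2}$. By \eqref{weighted} and the claim for $k=3$,
$$\Lambda\ge\E w\mu_A\mu_B=\E w(P_{\cK_A}\mu_A)\mu_B=\E w(P\mu_A)(P\mu_B)+O(\lambda\alpha^{-2})\ge1-o(1).$$
This proves part (b).

\section{Proof of Lemma \ref{angle}}\label{secangle}

For isotropic $b$ and $u\perp b$, both in $\one^\perp$, the Eichler transformation
$$\tau_{b,u}x=x+(x\cdot b)u-(x\cdot u)b-\tfrac12\|u\|(x\cdot b)b$$
belongs to $G_{\spn(b,u)}$. Direct computation gives $\tau_{b,u}\tau_{b,u'}=\tau_{b,u+u'}$ and $g\tau_{b,u}g^{-1}=\tau_{gb,gu}$. Fix a non-trivial additive character $\chi$ of $\F_q$.

Let $a\in U$ and $b\in U'$ be isotropic and orthogonal. Put $Y=U\cap\{a,b\}^\perp$ and $Y'=U'\cap\{a,b\}^\perp$. Let $Q$, $Q'$ and $\Pi_a$ be the averages over the groups
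$$\{\tau_{a,y}:y\in Y\}\subset G_U,\qquad\{\tau_{b,y'}:y'\in Y'\}\subset G_{U'},\qquad\{\tau_{b,ta}:t\in\F_q\}.$$
The third group commutes with the other two, and
$$\tau_{a,y}\tau_{b,y'}\tau_{a,y}^{-1}=\tau_{b,y'}\,\tau_{b,-(y\cdot y')a}.$$
On the subspace of $L^2(G)$ where $\tau_{b,ta}$ acts as $\chi(st)$, with $s\ne0$, we therefore have
$$Q\tau_{b,y'}Q=\chi(-s\,y\cdot y')\,Q\tau_{b,y'}Q\qquad\text{for all }y\in Y.$$
So $Q\tau_{b,y'}Q$ vanishes there unless $y'\perp Y$, and $QQ'Q$ has norm at most $q^{-\rk(Y,Y')}$ there. Hence
\begin{equation}\label{heis}
\|Q(1-\Pi_a)Q'\|_\op\le q^{-\rk(Y,Y')/2}.
\end{equation}

\emph{Part} (i). If $U'\subset U$ there is nothing to prove. Otherwise choose an isotropic $b\in U'\setminus U$, and put $Z=U+\F_qb$. It suffices to show that
\begin{equation}\label{step}
\|P_UP_{U'}-P_ZP_{U'}\|_\op\lesssim q^{2-\rho/2},
\end{equation}
using only $\rk(U,U')\ge\rho$ and $\rk U\ge\max\{\rho,5\}$. Indeed, these inequalities persist when $U$ is replaced by $Z$, and at most $d+1$ such steps lead to $U+U'$.

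Let $N=\{\tau_{b,u}:u\in U\cap b^\perp\}$. The space $U\cap b^\perp$ has rank at least $3$, so it has a basis of isotropic vectors $a_1,a_2,\dots$. Then
$$1-P_N=\sum_i(1-\Pi_{a_i})\Pi_{a_1}\cdots\Pi_{a_{i-1}}.$$
Apply \eqref{heis} with $a=a_i$. Here $P_U=P_UQ$, $P_{U'}=Q'P_{U'}$, the operator $Q'$ commutes with every $\Pi_{a_j}$, and $\rk(Y,Y')\ge\rho-4$. We obtain $\|P_U(1-P_N)P_{U'}\|_\op\lesssim q^{2-\rho/2}$. After taking adjoints, \eqref{step} thus follows from
\begin{equation}\label{horo}
\|P_NP_U-P_Z\|_\op\lesssim q^{2-\rk Z/2}.
\end{equation}

To prove \eqref{horo} we may work in $L^2(G_Z)$. Choose $v\in U^\perp$ with $v\cdot b=1$. Then $G_U$ is the stabilizer of $v$ in $G_Z$. A $G_U$-invariant function of mean zero has the form $\psi(g)=F(gv)$, where $F$ has mean zero on $\Sigma=G_Zv$. Let $n=\dim Z$, so that $|\Sigma|\approx q^{n-1}$. Writing points of $\Sigma$ as $v+u+cb$ with $u\in U$, we see that
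$$Nv=\{v+u-\tfrac12\|u\|b:\ u\in U\cap b^\perp\}=\{x\in\Sigma:\ x\cdot b=1\}.$$
This set has at least $q^{n-2}$ points. If $b\perp Z$, then $Nv=\Sigma$ and $P_N\psi=0$. Otherwise $gb$ is uniformly distributed on $\approx q^{n-1}$ points of $Z$, and
$$P_N\psi(g)=\frac1{q|Nv|}\sum_{s\ne0}\chi(-s)\sum_{x\in\Sigma}F(x)\chi(s\,x\cdot gb).$$
For each $s\ne0$, orthogonality gives
$$\sum_{y\in Z}\Big|\sum_{x\in\Sigma}F(x)\chi(s\,x\cdot y)\Big|^2=q^n\sum_{x-x'\in Z\cap Z^\perp}F(x)\overline{F(x')}\le q^{2n-\rk Z}|\Sigma|\,\|\psi\|_2^2.$$
Hence $\|P_N\psi\|_2^2\lesssim q^{-2(n-2)}q^{2n-\rk Z}\|\psi\|_2^2$, which is \eqref{horo}.

\medskip
\emph{Part} (ii). We move $U'$ so as to raise $\rho$. Let $W=U\cap U'^\perp$ and $W'=U'\cap U^\perp$. As long as both have rank at least $3$, there are isotropic vectors $a\in W\setminus W^\perp$ and $b\in W'\setminus W'^\perp$. They are orthogonal. For this choice $U=Y+W$ and $U'=Y'+W'$, so $\rk(Y,Y')=\rho$. Put $z=\tau_{b,a}\in G_{U+U'}$. Since $1-z=(1-z)(1-\Pi_a)$ and $z$ commutes with $Q$, \eqref{heis} gives
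$$\|P_UP_{U'}-P_UzP_{U'}\|_\op\le2q^{-\rho/2}.$$
For $u'\in U'$ we have $zu'=u'+(u'\cdot b)a$, so $U+zU'=U+U'$. As $zP_{U'}=P_{zU'}z$, it follows that
$$\lambda(U,U')\le\lambda(U,zU')+2q^{-\rho/2}.$$
The new pairing is $u\cdot zu'=u\cdot u'+(u\cdot a)(u'\cdot b)$. Because $a\not\perp W$ and $b\not\perp W'$, it has rank $\rho+1$, with kernels $W\cap a^\perp$ and $W'\cap b^\perp$. The ranks of the kernels drop by at most $2$, so the step can be made four times. Part (i), applied with rank $\rho+4$, finishes the proof.

\section{Estimation of averages over rotation groups: proof of Lemma \ref{gap}}\label{secgap}

We first obtain some power saving, a statement close to the algebraic regularity lemmas of Tao (\cite{Ta}) and of Pillay and Stonestrom (\cite{PS}). We then raise the exponent to $\frac12-\varepsilon$ by Deligne's theory of weights. Two facts are used about an affine variety over $\F_q$ defined by $O(1)$ equations of degree $O(1)$ in $O(1)$ variables.

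\begin{itemize}
\item[(LW)] If it has a rational point, then it has $(c+O(q^{-1/2}))q^e$ of them, for integers $e\ge0$ and $1\le c\lesssim1$. This follows from the Lang--Weil theorem (\cite{LW}), after repeatedly replacing each component not defined over $\F_q$ by the intersection of its conjugates.
\item[(Z)] Its number of $\F_{q^s}$-points is $\sum_j\pm\beta_j^s$ for all $s\ge1$, with $O(1)$ complex numbers $\beta_j$. This follows from Grothendieck's trace formula and Katz's bound on Betti numbers (\cite{Ka}).
\end{itemize}

\begin{lemma}\label{soft}
Let $M$ be a product of $m=O(1)$ operators $P_{T_{ij}}$, and let $\Gamma$ be generated by the groups that occur. Then $\|M-P_\Gamma\|_\op\lesssim q^{-\gamma}$, where $0<\gamma\le1$ depends only on $d$.
\end{lemma}

\begin{proof}
In this proof we use counting measure on $\Gamma$. Let $\delta_1$ be the unit mass at the identity, $\nu_n=(M^*M)^n\delta_1$ and $r_n=\|\nu_n\|_2^2$. Then $r_n$ is non-increasing and lies in $[|G|^{-1},1]$. It is the probability that a product of $4mn$ random elements of the groups $T_{ij}$ is the identity. By (LW),
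$$r_n=(c_n+O_n(q^{-1/2}))q^{-e_n},$$
with integers $e_n$ and $1\le c_n\lesssim_n1$. For large $q$, the $e_n$ are non-decreasing and bounded, and $c_{n+1}\le c_n$ whenever $e_{n+1}=e_n$. So $(c_{n+1},e_{n+1})=(c_n,e_n)$ for some $1\le n\lesssim1$. Fix this $n$, and write $\nu=\nu_n$ and $r=r_n$. Then $r-r_{n+1}\lesssim q^{-1/2}r$.

Let $\cS$ be the union of the groups that occur. By Pythagoras, each of the successive projections leading from $\nu$ to $\nu_{n+1}$ moves the vector by $O(q^{-1/4}\sqrt r)$. Hence $\|h\nu-\nu\|_2\lesssim q^{-1/4}\sqrt r$ for $h\in\cS$. The same bound follows for $h\in\cS^{3l+1}$, where $l=2mn$, and so $\langle h\nu,\nu\rangle>r/2$ for these $h$. Since $\sum_{h\in\Gamma}\langle h\nu,\nu\rangle=1$ and $\nu$ is a probability measure on $\cS^l$,
$$|\cS^{3l+1}|<2/r\le2|\cS^l|.$$
For $h\in\cS^{2l+1}$ the sets $h\cS^l$ and $\cS^l$ must then meet, so $h\in\cS^{2l}$. Therefore $\Gamma=\cS^{2l}$ and $|\Gamma|<2/r$. Averaging over $h\in\Gamma$, we find that
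$$\|M-P_\Gamma\|_\op^{2n}=\|(M^*M)^n-P_\Gamma\|_\op\le\|\nu-P_\Gamma\nu\|_1\le|\Gamma|^{1/2}\|\nu-P_\Gamma\nu\|_2\lesssim q^{-1/4}.$$
As $n=O(1)$, the lemma follows.
\end{proof}

The next lemma is a form of the standard orthogonality relations for trace functions.

\begin{lemma}\label{weights}
Let $\pi_1,\pi_2$ be morphisms from varieties over $\F_q$ to $\mathbb A^N$. For $x\in\F_{q^s}^N$, let $\phi_s(x)$ be the difference of the numbers of $\F_{q^s}$-points of $\pi_1^{-1}(x)$ and $\pi_2^{-1}(x)$. Then $\limsup_{s\to\infty}\big(\sum_x\phi_s(x)^2\big)^{1/s}$ is zero or an integer power of $q$.
\end{lemma}

\begin{proof}
Fix $\ell\nmid q$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. By the trace formula, $\phi_s$ is an integer combination of the trace functions of the sheaves $R^i\pi_{j!}\overline{\mathbb Q}_\ell$. These are mixed (\cite[Theorem 3.3.1]{De}). So $\mathbb A^N$ splits into finitely many smooth connected strata, on each of which $\phi_s=\sum_im_it_i$. Here the $m_i$ are non-zero integers, and the $t_i$ are the trace functions of pairwise non-isomorphic irreducible lisse sheaves $\mathcal F_i$, each pure of integer weight.

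It suffices to treat one stratum, of dimension $e$, on which this sum is non-empty. Let $w$ be the largest weight. The terms of weight $w$ are $O(q^{sw/2})$ and the others are $O(q^{s(w-1)/2})$, with constants independent of $s$. Suppose that $\mathcal F_i$ and $\mathcal F_j$ have weight $w$. By the trace formula and \cite[Theorem 3.3.1]{De},
$$q^{-s(w+e)}\sum_xt_i(x)\overline{t_j(x)}=\sum_\zeta\zeta^s+O(q^{-s/2}),$$
where $\zeta$ runs over the Frobenius eigenvalues on $H_c^{2e}(\mathcal F_i\otimes\mathcal F_j^\vee)$, divided by $q^e$. All $\zeta$ have modulus $1$. The multiplicity of $\zeta=1$ is that of the trivial representation in the semisimple representation $\mathcal F_i\otimes\mathcal F_j^\vee$, which is $\delta_{ij}$ by Schur's lemma. So $q^{-s(w+e)}\sum_x\phi_s(x)^2$ is bounded and has Ces\`aro limit $\sum m_i^2>0$, summed over the indices of weight $w$. The upper limit for this stratum is therefore $q^{w+e}$.
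\end{proof}

We now prove Lemma \ref{gap}. Let $M_1$ and $M_2$ be the products of the $P_{T_{ij}}$ over the edges of $\cG$ and of $\cH$, in any order, and let $k=\lceil1/\gamma\rceil$. Since $M^k-P_\Gamma=(M-P_\Gamma)^k$, Lemma \ref{soft} gives
\begin{equation}\label{approx}
M_1^kM_2^k-(M_1M_2)^k=P_\cG P_\cH-P_{\cG\cup\cH}+O(q^{-1})
\end{equation}
in operator norm. Both sides are $O(q^{-\gamma})$, because
$$P_\cG P_\cH-P_{\cG\cup\cH}=P_\cG(M_1M_2-P_{\cG\cup\cH})P_\cH.$$
The left side of \eqref{approx} is a difference of two averages over the same product of $L=O(1)$ conics. Let $R_1$ be obtained from it by changing the normalizing factor to $q^{-L}$, which multiplies it by a number $\approx1$. Define $R_s$ by the same construction over $\F_{q^s}$. Then $\|R_s\|_\op\lesssim q^{-\gamma s}$.

Let $R_s^{(n)}=\cdots R_sR_s^*R_s$, with $n$ factors, and put
$$a_n(s)=\sum_g\big(R_s^{(n)}\delta_1\big)(g)^2,\qquad b_n=\limsup_{s\to\infty}a_n(s)^{1/s}.$$
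We have $b_0=1$ and $b_{n+1}\le q^{-2\gamma}b_n$. The function $q^{snL}R_s^{(n)}\delta_1$ is a signed count of points in the fibres of $2^n$ maps from a product of conics to a space of matrices. By Lemma \ref{weights}, each $b_n$ is zero or an integer power of $q$. Hence $b_{n+1}\le b_n/q$, and $b_n\le q^{-n}$.

Applying (Z) to the fibre products of these maps, we get $a_n(s)=\sum_jm_j\beta_j^s$ with distinct $\beta_j$, non-zero integers $m_j$ and $\sum|m_j|\lesssim_n1$. The radius of convergence of $\sum_sa_n(s)z^s$ shows that $|\beta_j|\le b_n$. So $a_n(1)\lesssim_nq^{-n}$. Bounding the operator norm by the Hilbert--Schmidt norm,
$$\|R_1\|_\op^{2n}=\|R_1^{(n)}\|_\op^2\le|G|\,a_n(1)\lesssim_nq^{\binom{d+1}2-n}.$$
Take $n$ large in terms of $d$ and $\varepsilon$, and use \eqref{approx}. This proves Lemma \ref{gap}.

\section{Proof of Lemma \ref{move}}\label{secmove}

We may assume that $\cG=\cK_{\{0,1\}}\cup\cK_{\{2,\dots,d\}}$. Write $\Gamma=\Gamma_\cG$, and let $\fh$ be the span of the operators $gX_{ij}g^{-1}$ with $g\in\Gamma$ and $\{i,j\}\in\cG$.

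For $Y\in\fh$, the condition $hYh^{-1}\in\fh$ is given by quadratic equations in the parameters of $h\in T_{ij}$. It holds at all rational points of the conic, hence on the whole conic. Differentiating at the identity gives $[X_{ij},Y]\in\fh$. As $\fh$ is stable under conjugation by $\Gamma$, it is a Lie algebra.

Choose a basis of $\fh$ among the $gX_{ij}g^{-1}$, and consider the product map on the corresponding conics $gT_{ij}g^{-1}$. Its differential at the identity is injective. So some maximal Jacobian minor is non-zero at all but a fraction $O(q^{-1})$ of the rational points. On those points the map is $O(1)$-to-one, by B\'ezout's theorem. Therefore $|\Gamma|\gtrsim q^{\dim\fh}$.

The space $U=U_{\{2,\dots,d\}}=\{\one,\hat v_0,\hat v_1\}^\perp$ is non-degenerate, because $\|v_0-v_1\|\ne0$. The stabilizer of the pair $(v_0,v_1)$ in $G$ is $G_U\cong O(U)$, and $\fh$ contains $\mathfrak s=\spn\{u\wedge u':u,u'\in U\}$. With $D=\dim\fh-\dim\mathfrak s$ we get
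\begin{equation}\label{orbits}
|\Gamma v_0|\,|\Gamma_0v_1|\ge|\Gamma|/|G_U|\gtrsim q^D.
\end{equation}
In particular the lemma holds if $D\ge d+1$.

Put $n=-(n_2+\dots+n_d)\in U\setminus\{0\}$, and write $n_1=y+e$ with $y\in U$ and $e\in U^\perp$. The vector $e$ lies in $\spn(\one,\hat v_1-\hat v_0)$ and satisfies $e\cdot(\hat v_1-\hat v_0)=1$, so $\|e\|\ne0$. Since $n_0+n_1=n+\one$,
$$X_{01}=n\wedge y+\Xi+\one\wedge e,\qquad\text{where }\Xi=n\wedge e-y\wedge\one.$$
For skew-adjoint $Y$ we have $[Y,a\wedge b]=Ya\wedge b+a\wedge Yb$, and elements of $\mathfrak s$ annihilate $e$ and $\one$. If $(u_i)$ is an orthogonal basis of $U$, then $(u_i\wedge u_j)^2$ is a non-zero multiple of the projection onto $\spn(u_i,u_j)$. So the identity of $U$ is a polynomial without constant term in elements of $\mathfrak s$. The same polynomial in the corresponding commutators sends $\Xi+\one\wedge e\in\fh$ to $\Xi$. Thus $\fh$ contains
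$$\Xi,\qquad\one\wedge e,\qquad[\Xi,\one\wedge e]=\|e\|\,\one\wedge n,$$
and $D\ge3$.

For non-zero $x\in U$ we have $\mathfrak sx=U\cap x^\perp$. Hence the smallest $\mathfrak s$-invariant subspace containing $n$ is $U$, unless $d=3$ and $\|n\|=0$. Outside that case, $\fh$ contains $U\wedge\one$, then $n\wedge e$, and then $U\wedge e$. So $D\ge2d-1\ge d+1$.

Now let $d=3$ and $\|n\|=0$. The two isotropic lines of the plane $U$ are eigenlines of $X_{23}$, with eigenvalues $\pm\beta\ne0$; say $X_{23}n=\beta n$. If $y\notin\F_qn$, then
$$\beta\Xi-[X_{23},\Xi]=(X_{23}y-\beta y)\wedge\one,$$
where $X_{23}y-\beta y$ spans the other isotropic line. So $D\ge4=d+1$. If $y\in\F_qn$, then $n$ is orthogonal to $n_0$ and $n_1$. So $T_{01}$ fixes $n$, and $\Gamma$ preserves the line $\F_qn$. Then $\Gamma v_0$ lies in the plane $\{x:n\cdot\hat x=0\}$, and \eqref{orbits} with $D\ge3$ finishes the proof.

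\section{Estimation of spherical averages: proof of Lemma \ref{sphere}}\label{secsphere}

We use the standard computation of the Fourier transform of a sphere, as in \cite{HI}. Let $\widehat E(m)=q^{-d}\sum_xE(x)\chi(-x\cdot m)$, so that $\sum_m|\widehat E(m)|^2=\alpha$. Expanding the square and averaging over translations,
$$\|P_\Gamma f_i-1\|_2^2=\frac{\alpha^{-2}}{|\Gamma|}\sum_{h\in\Gamma}\sum_{m\ne0}|\widehat E(m)|^2\ \E_O\,\chi\big(m\cdot O(hv_i-v_i)\big),$$
where $O$ is a uniformly random orthogonal matrix. The terms with $hv_i=v_i$ contribute at most $\alpha^{-1}|\Gamma v_i|^{-1}$.

For the other terms, Witt's theorem shows that $O(hv_i-v_i)$ is uniform on the $\approx q^{d-1}$ non-zero points of a sphere $\{\|x\|=t\}$. Let $\eta$ be the quadratic character. For $m\ne0$, completing the square gives
$$\Big|\sum_{\|x\|=t}\chi(m\cdot x)\Big|=q^{\frac d2-1}\Big|\sum_{j\ne0}\eta(j)^d\chi\Big(jt+\frac{\|m\|}{4j}\Big)\Big|\lesssim q^{\lfloor d/2\rfloor}.$$
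For even $d$ this is the trivial bound. For odd $d$ the sum over $j$ is zero, a Gauss sum or a Sali\'e sum, so it is at most $2\sqrt q$ (\cite[Lemma 12.4]{IK}). Since $d-1-\lfloor d/2\rfloor=\lfloor(d-1)/2\rfloor$, the lemma follows.

\section{Proof of Theorem \ref{sharp}}

(i) Let $q=p^m$. Write elements of $\F_q=\F_p[\vartheta]$ as polynomials in $\vartheta$ of degree less than $m$. If $m=2l$, let $I$ consist of those of degree less than $l$. If $m=2l+1$, let $I$ consist of those of degree at most $l$ whose coefficient of $\vartheta^l$ is an integer in $[0,\sqrt{(p-1)/d})$. In both cases $|I|\ge\sqrt{q/(2d)}$.

For $a_0,\dots,a_d\in I$, the coefficient of $\vartheta^{m-1}$ in $\sum_{i=1}^d(a_i-a_0)^2$ is an integer in $[0,p-1)$. So this sum never equals $-\vartheta^{m-1}$. Choose $\xi\in\F_q^d$ with $\|\xi\|=-\vartheta^{m-1}$, and let $E=\{x:\xi\cdot x\in I\}$, which has $|I|q^{d-1}$ points. If $z,z+Oe_1,\dots,z+Oe_d$ all lay in $E$, their dot products $a_0,\dots,a_d$ with $\xi$ would satisfy
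$$\sum_{i=1}^d(a_i-a_0)^2=\sum_{i=1}^d(\xi\cdot Oe_i)^2=\|\xi\|,$$
a contradiction.

(ii) Since $-1$ is a square, there are coordinates in which the quadratic form is $xy$. Its linear isometries are $(x,y)\mapsto(tx,y/t)$ and $(x,y)\mapsto(ty,x/t)$ with $t\ne0$. So in every copy of the triangle $(0,0),(1,1),(2,-1)$, the first coordinates form a non-constant three-term arithmetic progression. Take $E=I\times\F_p$, where $I\subset[0,p/2)$ is Behrend's set (\cite{Be}) of at least $pe^{-c\sqrt{\log p}}$ integers with no such progression.

\end{document}
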